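\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Claim}{Claim}
\def\demo{\noindent{\bf Proof.} }
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\S{{\mathbb S}}
\def\F{{\mathbb F}}
\def\NN{{\mathcal N}}
\def\Nrd{\operatorname{Nrd}}
\def\ord{\operatorname{ord}}

\begin{document}

\title{On finite group actions on homology $3$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that infinitely many finite groups act non-freely on integral homology
$3$-spheres although they do not act on the $3$-sphere. They belong to a family
indexed by three primes, in which the existence of an action is shown to be
equivalent to a system of congruences between units of cyclotomic fields.
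Moreover, we show that $PSL(2,q)$ acts on a mod $2$ homology $3$-sphere for
every odd prime power $q\ge5$. This completes the list of simple groups acting
on such manifolds. Both results rest on an equivariant surgery theorem for
actions in which every involution has an axis.
\end{abstract}

\section{Introduction}

A closed oriented $3$-manifold $M$ is an \emph{integral homology sphere} if
$H_1(M)=0$, and a \emph{mod $k$ homology sphere} if $H_1(M;\Z/k)=0$. All our
actions are smooth, faithful and orientation preserving. For a prime $p$, the
$p$-fold cyclic branched cover of a knot in $\S^3$ is a mod $p$ homology sphere,
and two knots with the same cover are compared through the group generated by
their deck transformations. For this reason the bounds of M.~Boileau and
L.~Paoluzzi \cite{BP} on knots sharing a cyclic branched cover, and the related
bounds in \cite{BPZ} and \cite{BFMPZ}, lead to a basic question: which finite
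groups act on homology $3$-spheres?

\bigskip

The finite groups acting on $\S^3$ are the subgroups of $SO(4)$ \cite{DL}. To
our knowledge, the only other groups known to act on an integral homology sphere
come from J.~Milnor's family $Q(8a,b,c)$ \cite{Mi1}. Some of these act
\emph{freely}, by work of R.~J.~Milgram \cite{Mg} and I.~Madsen \cite{Ma}. For
non-free actions the known results are restrictions. B.~Zimmermann \cite{Z1}
showed that a non-solvable group acting on an integral homology sphere is a
subgroup of $SO(4)$, apart from two undecided families. M.~Mecchia and
B.~Zimmermann \cite{MZ} showed that a non-abelian simple group acting on a mod
$2$ homology sphere is some $PSL(2,q)$ with $q$ odd. Examples for various small
$q$ are given in \cite{Z2}, where the exact classification is left open.

The main goal of this article is to construct non-free actions of groups which
have no linear model.

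\begin{Definition}
Let $a,b,c$ be distinct odd primes, let $C_p$ be cyclic of order $p$, and let
$V=\{1,v_a,v_b,v_c\}$ be a four-group. We set
$$G(a,b,c)=(C_a\times C_b\times C_c)\rtimes V,$$
where $v_p$ centralises $C_p$ and inverts the two other factors.
\end{Definition}

This is the quotient of $Q(8a,b,c)$ by its centre. Put $\zeta_p=e^{2\pi i/p}$,
$\eta_p=\zeta_p+\zeta_p^{-1}$ and $\pi_p=2-\eta_p$. For a non-empty set
$I\subset\{a,b,c\}$ let $R_I=\Z[\eta_p:p\in I]$, with field of fractions $K_I$.
We omit braces in subscripts.

\begin{Definition}
A \emph{coherent family} consists of seven elements $d_I\in R_I$ such that $d_p$
generates the ideal $\pi_pR_p$, $d_I$ is a unit when $|I|\ge2$, and
$d_{I\cup p}\equiv d_I \bmod \pi_p$ whenever $p\notin I$.
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $G=G(a,b,c)$. Then:
\begin{itemize}
\item[(i)] $G$ acts on an integral homology $3$-sphere if and only if there is a
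coherent family.
\item[(ii)] Such an action exists if $b\equiv1 \bmod 4$, $a\equiv c\equiv3
\bmod 4$ and $a\equiv c\equiv1 \bmod b$.
\item[(iii)] No such action exists if $a\equiv b\equiv c\equiv3\bmod4$. However,
for all $a,b,c$ and all $k\ge2$, $G$ acts on a mod $k$ homology $3$-sphere.
\end{itemize}
\end{Theorem}

The groups $G(a,b,c)$ have no faithful real representation of dimension less
than $6$, and they contain a four-group. With Dirichlet's theorem on primes in
progressions we obtain:

\begin{Corollary}\label{cor:exotic}
There are infinitely many finite groups which act on an integral homology
$3$-sphere, but act neither on $\S^3$ nor freely on any integral homology
$3$-sphere. One of them is $G(11,5,31)$, of order $6820$.
\end{Corollary}

Part (iii) shows that integral homology spheres obey a global constraint which
no finite set of primes detects. For mod $2$ homology spheres we settle the
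problem left open in \cite{Z2}.

\begin{Theorem}\label{thm:simple}
A finite non-abelian simple group acts on a mod $2$ homology $3$-sphere if and
only if it is isomorphic to $PSL(2,q)$ for an odd prime power $q\ge5$.
\end{Theorem}

L.~Paoluzzi \cite[Question 1]{Pa} asks how much of the theory of cyclic branched
covers survives for knots in homology spheres. If the deck involution of a knot
in $\S^3$ lies in a non-abelian simple group of diffeomorphisms of the cover,
this group is $PSL(2,5)$ \cite{Z2}. In contrast:

\begin{Corollary}\label{cor:knots}
For every odd $q\ge5$, there is a knot in a mod $2$ homology sphere whose
$2$-fold branched cover has an action of $PSL(2,q)$ containing the deck
involution. The same holds for the groups of Theorem \ref{thm:main}(ii), with a
knot in an integral homology sphere.
\end{Corollary}

We do not classify all the groups acting on integral homology spheres, and we do
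not claim that the quotients of our actions are homeomorphic to $\S^3$.

Our main task will be to kill homology by surgery on $G$-invariant links whose
components are permuted freely. We first do this at finitely many primes, using
the following result. The \emph{singular set} of a group action is the set of
points with non-trivial stabiliser.

\begin{Theorem}\label{thm:local}
Let a finite group $G$ act on a closed, connected, oriented $3$-manifold $M$,
and let $\Pi$ be a finite set of primes. Assume that:
\begin{itemize}
\item[(1)] every involution of $G$ generates the stabiliser of some point;
\item[(2)] for $p\in\Pi$, a Sylow $p$-subgroup $P$ has an orthogonal action on
$\S^3$ and there is a $P$-map $M\to\S^3$, of degree prime to $p$, which restricts
to a homeomorphism between the singular sets of $P$;
\item[(3)] if $2\in\Pi$, every non-trivial element of odd order which is
conjugate to its inverse is inverted by an involution; for odd $p\in\Pi$, no
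absolutely simple $G$-module in characteristic $p$ has a non-zero invariant
alternating form.
\end{itemize}
Then an equivariant surgery away from the singular set of $G$ turns $M$ into a
mod $p$ homology sphere for all $p\in\Pi$.
\end{Theorem}

Equivariant surgery was used by D.~Cooper and D.~Long \cite{CL} to construct
free actions on rational homology spheres, and was adapted to non-free actions
in \cite{BFMPZ}. The key point here is that a surgery curve may be pushed across
the axis of an involution. The analogous move in high dimensions is due to
M.~Morimoto \cite{Mo}. Hypothesis (3) at the prime $2$ is suggested by the work
of R.~Gow and J.~Murray \cite{GM}. The passage from finitely many primes to all
of them is modelled on R.~Swan's finiteness obstruction \cite{Sw}, on its
computation by units in \cite{Mg,Ma}, and on the construction of lattices with a
given discriminant form \cite{Ni}.

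\section{Equivariant surgery}

Let $\Lambda=\Z[G]$, with the involution $g^*=g^{-1}$. We write $\Z_p$ for the
$p$-adic integers and $\Lambda_p=\Z_p[G]$. A matrix $A$ is \emph{Hermitian} if
$A^*=A$. The reduced norm $\Nrd A$ is the central element whose value on an
irreducible representation is the determinant of $A$ in that representation.

If $p\nmid|G|$, then $\Lambda_p$ is a product of matrix algebras over unramified
extensions of $\Z_p$. A finite $\Lambda_p$-module $T$ then has a square
presentation matrix, whose reduced norm generates the \emph{order ideal} $\ord T$
of the centre.

A \emph{$G$-link} in $M$ is an invariant, framed, oriented link $L$ which misses
the singular set and whose components are permuted freely. Surgery on $L$ gives
a $G$-manifold $M_L$. If $L$ consists of $n$ orbits, then $F=H_1(L)=\Lambda^n$.
We give $F$ the scalar product for which the components are orthonormal, so that
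its symmetric $G$-endomorphisms are the Hermitian matrices. By general position
there are $G$-links for which $F\to H_1(M)$ is onto. We say that they
\emph{generate}.

Put $K=H_2(M,L)$. Let $X:K\to F$ be the boundary map, and let $Y:K\to F$ record
the intersection numbers of a relative cycle with the parallels of the
components. If $M$ is a rational homology sphere, then $X$ is injective and
$Y=BX$, where $B$ is the rational linking matrix of $L$. It is a Hermitian
matrix over $\Q[G]$.

\begin{Lemma}\label{lem:link}
Let $L$ be a generating $G$-link.
\begin{itemize}
\item[(a)] $K\otimes\Q\cong F\otimes\Q$ as $G$-modules. The map $(X,Y):K\to
F\oplus F$ is a split injection of abelian groups, and $\langle Xk,Yk'\rangle=
\langle Yk,Xk'\rangle$ for all $k,k'\in K$.
\item[(b)] $H_1(M_L)$ is the cokernel of the transpose of $Y$.
\item[(c)] Under hypothesis (1), for any Hermitian $A$ over $\Lambda$ one can
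move $L$ by an equivariant homotopy and a change of framing so that $Y$ becomes
$Y+AX$.
\end{itemize}
\end{Lemma}

\demo
{\bf (a), (b)} The sequence $0\to H_2(M)\to K\to F\to H_1(M)\to0$ is exact, and
$H_2(M;\Q)\cong H_1(M;\Q)$ as $G$-modules. This gives the first assertion, and
shows that $K$ is torsion free.

Let $E$ be the exterior of $L$. As $H_1(M,L)$ is free abelian, duality gives
$H_1(E)=H^2(M,L)=\operatorname{Hom}(K,\Z)$. Meridians and parallels correspond
to the coordinates of $X$ and of $Y$. This proves (b). Since $L$ generates,
meridians and parallels span $H_1(E)$, so $(X,Y)$ splits. The last identity is
the symmetry of linking numbers of null-homologous cycles.

\medskip\noindent{\bf (c)} Drag the relative cycles along with $L$. When one
strand passes through another, the intersection number of a cycle with the
parallel of each strand changes by the coefficient of the other strand in its
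boundary, with a common sign. Let $L_1,\dots,L_n$ represent the orbits. We use
three moves, each performed equivariantly and with either sign.

A change of framing of $L_j$ contributes $\pm1$ to $A_{jj}$. A crossing change
between $L_j$ and a different component, the translate of $L_k$ by $g$,
contributes $\pm g$ and $\pm g^{-1}$ to the two entries indexed by $j$ and $k$.
Finally, let $\tau$ be an involution, and push a finger of $L_j$ across the axis
of $\tau$ at a point with stabiliser $\langle\tau\rangle$. Then $L_j$ crosses
its image under $\tau$ exactly once, which contributes $\pm\tau$ to $A_{jj}$.
These matrices generate the additive group of Hermitian matrices.
\qed

\begin{Lemma}\label{lem:order}
Let $L$ be a $G$-link such that $M$ and $M_L$ are rational homology spheres.
\begin{itemize}
\item[(a)] If both are mod $p$ homology spheres, then $B\in GL_n(\Lambda_p)$.
\item[(b)] If $p\nmid|G|$, then $\ord H_1(M_L;\Z_p)=\Nrd(B)\ord H_1(M;\Z_p)$.
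\end{itemize}
\end{Lemma}

\demo
In $H_1(E;\Z_p)$ the meridians and the parallels span free submodules of rank
$n$, with quotients $H_1(M;\Z_p)$ and $H_1(M_L;\Z_p)$. Rationally, $B$ expresses
the parallels in terms of the meridians.
\qed

\bigskip

The next lemma is where the third move is needed.

\begin{Lemma}\label{lem:lift}
Let $S$ be the quotient of $\F_p[G]$ by its radical. If $p=2$, assume hypothesis
(3). Then every Hermitian matrix over $S$ lifts to a Hermitian matrix over
$\Lambda$.
\end{Lemma}

\demo
It suffices to lift the diagonal entries. \emph{Traces} $x+x^*$ clearly lift,
and for odd $p$ every Hermitian element is a trace. Let $p=2$, and let $W$ be
the group of Hermitian elements of $S$ modulo traces.

Only those simple factors $M_d(k)$ of $S$ contribute to $W$ which are stable
under $*$, with $*$ trivial on $k$. Each contributes the symmetric matrices
modulo the alternating ones, that is $k^d$. The formula $x\cdot h=xhx^*$ makes
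$W$ an $S$-module, and $W$ is a sum of pairwise non-isomorphic simple modules,
one for each such factor. The elements which lift form a submodule containing
the classes of $1$ and of all involutions. If this submodule is proper, there is
such a factor in which $1$ and all involutions are traces.

Let $\varphi$ be the matrix trace of this factor. If $\sigma^*=\sigma$, then
$$\varphi((x+x^*)\sigma)=\varphi(x\sigma)+\varphi((\sigma x)^*)
=2\varphi(x\sigma)=0.$$
So $\varphi$ vanishes at $1$ and on products of two involutions. By (3), it
vanishes on all elements of odd order conjugate to their inverses.

By Brauer's theorem \cite[\S18]{Se}, the trace functions of the simple
$\overline{\F}_2[G]$-modules are a basis of the $\overline{\F}_2$-valued class
functions on elements of odd order. Inversion permutes this basis and fixes its
element $\varphi$. Because of the vanishing just proved, we can write
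$\varphi(g)=\theta(g)+\theta(g^{-1})$ for a class function $\theta$. The
coefficient of $\varphi$ in the right-hand side is zero, a contradiction.
\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{thm:local}.} Choose a generating $G$-link
$L$ and fix $p\in\Pi$.

\medskip\noindent{\bf Step 1.} The $\Lambda_p$-module $K_p=K\otimes\Z_p$ is free
of rank $n$.

Attach a disc to $M$ along each component of $L$. The resulting complex $\hat M$
has $H_1=0$ and $H_2=K$, and the map in (2) extends to a $P$-map $\hat M\to\S^3$.
As this map is a homeomorphism on singular sets, its algebraic mapping cone over
$\Z_p$ is quasi-isomorphic to a finite complex of free $\Z_p[P]$-modules. As the
degree is prime to $p$, the only homology of the cone is $K_p$. Hence $K_p$ has
finite projective dimension over $\Z_p[P]$. Being torsion free, it is projective
over $\Z_p[P]$, and so over $\Lambda_p$. A projective $\Lambda_p$-module is
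determined by its character \cite[\S16]{Se}, so Lemma \ref{lem:link}(a)
concludes.

\medskip\noindent{\bf Step 2.} There is a Hermitian $A$ over $\Lambda$ such that
$Y+AX$ is invertible over $\Lambda_p$.

By Step 1 we can view $X$ and $Y$ as square matrices, with $X^*Y=Y^*X$. Since
$K_p$ is projective, the injection $(X,Y)$ splits over $\Lambda_p$. So $X$ and
$Y$ have no common kernel in any simple factor of $M_n(S)$. By Nakayama's lemma
and Lemma \ref{lem:lift}, it is enough to solve the problem in these factors.

Consider two factors exchanged by $*$. In the first, choose $A$ so that $Y+AX$
is invertible. This determines $A$ in the second. There $Y+AX$ is invertible
too, for the identity $X^*(Y+AX)=(Y+AX)^*X$ shows that a vector killed by $Y+AX$
is killed by $X$.

On a factor stable under $*$, the involution is adjoint to a symmetric or
Hermitian matrix $Q$ over a finite field; for odd $p$ this uses (3). Replacing
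$Y$ and $A$ by $QY$ and $QA$, we may assume $Q=1$. We can also replace $(X,Y)$
by $(gXh,(g^*)^{-1}Yh)$ with $g,h$ invertible, and so assume
$X=\operatorname{diag}(1,0)$ in block form. Then $Y_{11}$ is Hermitian,
$Y_{12}=0$ and $Y_{22}$ is invertible. Take $A=\operatorname{diag}(1-Y_{11},0)$.

\medskip\noindent{\bf Step 3.} The condition in Step 2 depends only on $A$
modulo $p$. By the Chinese remainder theorem one matrix $A$ serves for all
$p\in\Pi$. Parts (c) and (b) of Lemma \ref{lem:link} finish the proof.
\qed

\bigskip

At the prime $2$, hypothesis (2) will be checked as follows.

\begin{Lemma}\label{lem:degree}
Let a $2$-group $P$ act on $M$ and orthogonally on $\S^3$, with $P$-homeomorphic
singular sets. If some point $x\in M$ has stabiliser of order $2$, then there is
a map as in (2).
\end{Lemma}

\demo
Near $x$ and near its image $y$, the stabiliser acts by a half-turn. So we can
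arrange that the homeomorphism extends to an equivariant local diffeomorphism
near the orbit of $x$. The remaining cells of $M$ are permuted freely and $\S^3$
is $2$-connected, so the map extends equivariantly to $M$. Make it transverse to
$y$ on the free part. The preimage of $y$ consists of $x$ and of pairs of points
exchanged by the stabiliser of $x$. Hence the degree is odd.
\qed

\bigskip

We now treat all the remaining primes at once.

\begin{Proposition}\label{prop:global}
Let $G$ be a group of even order such that $\Q[G]$ is a product of matrix
algebras over fields. Let $G$ act on $M$, satisfying (1), with $H=H_1(M)$ finite
of order prime to $|G|$. Assume that there is an invertible central element
$\delta=\delta^*$ of $\Q[G]$ such that:
\begin{itemize}
\item[(a)] for $p\nmid|G|$, $\delta$ generates $\ord(H\otimes\Z_p)$;
\item[(b)] for $p\mid|G|$, $\delta$ is the reduced norm of an invertible
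Hermitian matrix over $\Lambda_p$.
\end{itemize}
Then surgery on some $G$-link in $M$ gives an integral homology sphere.
\end{Proposition}

\demo
We say that a non-singular Hermitian matrix $A$ \emph{presents} the form
$\langle x,A^{-1}y\rangle \bmod\Z$ on its cokernel. We shall present the linking
form of $M$ over $\Lambda$.

The involution $*$ is positive, so it preserves each factor $M_d(k)$ of $\Q[G]$.
Either $k$ is totally real and $*$ is adjoint to a symmetric matrix, or $k$ is a
CM field and $*$ is adjoint to a Hermitian matrix. Thus Hermitian $n\times n$
matrices over this factor correspond to quadratic, respectively Hermitian, forms
of rank $nd$ over $k$. The determinant of the form is the reduced norm times a
constant.

\medskip\noindent{\bf Step 1.} For some $n\ge3$ and every $p$, the $p$-part of
the linking form is presented by a Hermitian $A_p\in M_n(\Lambda_p)$ with
$\Nrd A_p=\delta$.

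For $p\mid|G|$ this is (b). Otherwise $p$ is odd and $\Lambda_p$ is a product of
algebras $M_d(O)$. On a factor stable under $*$, Morita equivalence turns the
linking form into a symmetric or Hermitian linking form over $O$. Such a form is
an orthogonal sum of cyclic ones, so it is presented by a diagonal matrix. By
(a), adding diagonal entries which are units makes the size a multiple of $d$
and the reduced norm equal to $\delta$. On two factors exchanged by $*$ the form
is determined by the module, and any presentation matrix with the right
determinant will do. Only finitely many $p$ divide $|G||H|$, so after adding
identity blocks all matrices have the same size.

\medskip\noindent{\bf Step 2.} There is a Hermitian $A'\in M_n(\Q[G])$, with
$\Nrd A'=\delta$, which is congruent to $A_p$ over $\Q_p[G]$ for all $p$.

Over a CM field, a Hermitian form is determined at each finite place by its rank
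and determinant \cite[Chap.~10]{Sc}, so any $A'$ with reduced norm $\delta$ will
do. Over a totally real field, we are given quadratic forms at all finite places,
with a common global determinant and with almost all Hasse invariants trivial.
Choose forms with this determinant at the real places. Changing the negative
index by $2$ at one real place changes the Hasse invariant there, so we can make
the product of all Hasse invariants trivial. Such a collection comes from a
global form \cite[72:1]{OM}. Rescaling a basis vector gives the exact
determinant.

\medskip\noindent{\bf Step 3.} The linking form is presented by a Hermitian
$A\in M_n(\Lambda)$.

Write $A_p=g_p^*A'g_p$. For almost all $p$ we may take $A_p=A'$ and $g_p=1$. We
have $\Nrd(g_p)\Nrd(g_p)^*=1$. Multiplying $g_p$ by reflections of $A'$, unitary
ones in the CM case, we get $\Nrd g_p=1$. By strong approximation for special
linear groups \cite[Thm 7.12]{PR}, there is $g\in GL_n(\Q[G])$ with
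$g_p^{-1}g\in GL_n(\Lambda_p)$ for all $p$. Then $A=g^*A'g$ is congruent to
$A_p$ over $\Lambda_p$ for all $p$, as required.

\medskip\noindent{\bf Step 4.} Choose a $G$-link representing the generators of
$H=\Lambda^n/A\Lambda^n$. Then $X$ identifies $K$ with $A\Lambda^n$, and
$B-A^{-1}$ is a Hermitian matrix over $\Lambda$. By Lemma \ref{lem:link}(c) we
can arrange that $B=A^{-1}$. Then $Y$ is an isomorphism, and $H_1(M_L)=0$.
\qed

\section{Actions of the groups $G(a,b,c)$}

In this section we prove part (i) of Theorem \ref{thm:main}. Let $G=G(a,b,c)$,
$m=abc$ and $C=C_a\times C_b\times C_c$. The letters $p,q,r$ denote $a,b,c$ in
some order. Fix generators $t_p$ of $C_p$. Let $\psi_I$ be the character of $C$
sending $t_p$ to $\zeta_p$ for $p\in I$ and to $1$ otherwise, and let
$\Z[\zeta_I]$ be the ring generated by its values. Put $G_p=G/(C_q\times C_r)$.

We have $\Q[G]=\prod_I\Q(\zeta_I)\rtimes V$, where $I$ runs over all subsets of
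$\{a,b,c\}$. The term indexed by $I$, called the \emph{level} $I$, is:
\begin{itemize}
\item $\Q[V]=\Q^4$ for $I=\emptyset$;
\item $M_2(K_p)\times M_2(K_p)$ for $I=\{p\}$, the two factors $(p,+)$ and
$(p,-)$ being distinguished by the value $\pm1$ of $v_p$;
\item $M_4(K_I)$ for $|I|=2$;
\item $M_4(K')$ for $|I|=3$, where $K'=\Q(\zeta_m)^V$ is a CM field with real
subfield $K_{abc}$.
\end{itemize}
So the irreducible real representations have dimension $2$, $4$ or $8$ when
they are non-trivial on one, two or three of the groups $C_p$. In particular a
faithful real representation has dimension at least $6$. Moreover every
self-dual irreducible complex representation is real.

Suppose that $G$ acts on a rational homology sphere $M$ and that $C$ acts
freely. For $I\neq\emptyset$, the cellular complex of $M$ becomes acyclic over
$\Q(\zeta_I)$. Let $\Theta_I$ be its Reidemeister torsion \cite{Mi2,Tu}. The
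family $(\Theta_I)$ is well defined up to multiplication by
$(\varepsilon\psi_I(g))_I$, with $\varepsilon=\pm1$ and $g\in C$ independent of
$I$. We use the convention in which, for a prime $\ell\nmid m$, $\Theta_I$
generates the order ideal of $H_1(M)\otimes_{\Z[C]}(\Z_\ell\otimes\Z[\zeta_I])$.

\begin{Lemma}\label{lem:torsion}
Assume that $\Theta_a$, $\Theta_b$ and $\Theta_c$ are real. Then:
\begin{itemize}
\item[(a)] $\Theta_I\in K_I$ for all $I\ne\emptyset$.
\item[(b)] If $M$ is a mod $p$ homology sphere and $p\notin I\neq\emptyset$, then
$\Theta_I$ and $\Theta_{I\cup p}$ are units at $p$, and
$\Theta_{I\cup p}\equiv\Theta_I\bmod\pi_p$.
\end{itemize}
\end{Lemma}

\demo
{\bf (a)} By duality for torsions,
$\overline{\Theta}_I=\varepsilon\psi_I(g)\Theta_I$ for one pair
$(\varepsilon,g)$ and all $I$. The three cases $I=\{p\}$ force $\varepsilon=1$
and $g=1$. Each $v\in V$ acts on $M$ normalising $C$, so the corresponding
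Galois automorphism satisfies a relation of the same kind. Again
$(\varepsilon,g)$ is trivial. The fixed field of $V$ and complex conjugation is
$K_I$.

\medskip\noindent{\bf (b)} The ring $(\Z_p\otimes\Z[\zeta_I])[C_p]$ is a direct
factor of $\Z_p[C]$, and the complex of $M$ is acyclic over it. Its torsion
there is a unit. The values of this unit at $t_p=1$ and $t_p=\zeta_p$ are
$\Theta_I$ and $\Theta_{I\cup p}$. They are congruent modulo $1-\zeta_p$, hence
modulo $\pi_p$ by (a).
\qed

\bigskip

\noindent{\bf Proof of necessity in Theorem \ref{thm:main}(i).}
Let $G$ act on an integral homology sphere $M$. If some $C_p$ had a fixed point,
its fixed-point set would be a $G$-invariant circle, by Smith theory. A finite
group preserving a circle has an abelian subgroup of index at most $2$, and $G$
has none. So $C$ acts freely.

The complex of $M$ is then a free $\Z[C]$-complex with the homology of $\S^3$.
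Such complexes are classified up to homotopy by a generator of $H^4(C;\Z)$, and
every generator is realised by a lens space. Therefore
$$\Theta_I^{-1}=\psi_I\bigl(u(g-1)(g'-1)\bigr)$$
for a unit $u$ of $\Z[C]$ and generators $g,g'$ of $C$. This is a unit if
$|I|\ge2$, and it generates the ideal $(1-\zeta_p)^2$ if $I=\{p\}$. Every unit
of $\Z[\zeta_p]$ is a real unit times a power of $\zeta_p$, so we can normalise
$\Theta_a,\Theta_b,\Theta_c$ to be real. By Lemma \ref{lem:torsion},
$d_I=\Theta_I^{-1}$ is a coherent family.
\qed

\bigskip

For the converse we start from an explicit manifold. Write
$[k]_p=\zeta_p^{k/2}-\zeta_p^{-k/2}$, the exponents being taken modulo $p$. If
$C$ acts freely on a $G$-manifold $M$, write $M^{(p)}=M/(C_q\times C_r)$. It is
a $G_p$-manifold.

\begin{Lemma}\label{lem:model}
Given $k_p\in(\Z/p)^\times$ for $p=a,b,c$, there is a $G$-manifold $M_0$, on
which $C$ acts freely, with the following properties.
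\begin{itemize}
\item[(a)] The hypotheses of Theorem \ref{thm:local} hold for every finite set
$\Pi$.
\item[(b)] $H_1(M_0/C)\cong\Z/m$. Moreover $H_1(M_0^{(p)})\cong(\Z/qr)[C_p]$ as a
$C_p$-module, and $v_p$ acts on it as $-1$.
\item[(c)] The torsion of $M_0$ at $\psi_p$ is
$\Theta^0_p=qr/([1]_p[k_p]_p)$, simultaneously for $p=a,b,c$.
\end{itemize}
\end{Lemma}

\demo
Let $L_p$ be the oriented lens space with group $C_p$ whose universal cover has
boundary maps $t_p-1$, $1+t_p+\dots+t_p^{p-1}$ and $t_p^{k_p}-1$. Let $V$ act on
$L_p$ through $\S^3\subset\mathbb C^2$, with $v_p(z,w)=(z,-w)$ and with $v_q$
complex conjugation. Then $v_p$ acts trivially on $H_1(L_p)$, while $v_q$ and
$v_r$ act as $-1$. There are two fixed points of $V$. Form the equivariant
connected sum $N_0=L_a\sharp L_b\sharp L_c$ at fixed points, and let $M_0$ be its
universal abelian cover. The lifts of $V$ form a group isomorphic to $G$.

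\medskip\noindent{\bf (a)} Stabilisers embed in $V$, and every involution is
conjugate into $V$, so (1) holds. As $N_0$ is a mod $2$ homology sphere, $v_p$
fixes one circle in it. This circle represents a generator of the summand $C_p$
of $H_1(N_0)$. Its preimage therefore has $qr$ components, one for each of the
$qr$ conjugate involutions in the coset $v_pC$. So each involution of $G$ fixes
one circle in $M_0$. The singular set of $V$ in $M_0$ thus consists of three
circles through two fixed points, as for $V\subset SO(3)\subset SO(4)$. Lemma
\ref{lem:degree} gives (2) at the prime $2$.

At $p$, the map $M_0/C_p\to N_0\to L_p$ has degree $qr$ and lifts to the
required $C_p$-map $M_0\to\S^3$. At the other primes, use any map of degree one.

An element of $C$ is conjugate to its inverse only if it lies in some
$C_q\times C_r$, and then $v_p$ inverts it. In odd characteristic $\ell$, the
simple modules are those of $G$, or of $G/C_\ell$ if $\ell\mid m$. This group
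has order prime to $\ell$ and its self-dual irreducible representations are
real. Hence (3) holds.

\medskip\noindent{\bf (b)} $M_0^{(p)}$ is the connected sum of $\S^3$ with $p$
copies of $L_q$ and $p$ copies of $L_r$. They are attached along the axis of
$v_p$ and permuted freely by $C_p$.

\medskip\noindent{\bf (c)} $N_0$ has one vertex, cells $e^1_p,e^2_p$ for
$p=a,b,c$, and one $3$-cell. In $M_0$,
$$\partial e^1_p=(t_p-1)e^0,\qquad \partial e^2_p=(1+\dots+t_p^{p-1})e^1_p,
\qquad \partial e^3=\sum_p(t_p^{k_p}-1)e^2_p.$$
The torsion at $\psi_p$ is $qr/((\zeta_p-1)(\zeta_p^{k_p}-1))$. Its sign does not
depend on $p$, since permuting $a,b,c$ permutes the $1$-cells and the $2$-cells
in the same way. Multiply by $\prod_p t_p^{(1+k_p)/2}$.
\qed

\bigskip

Lemma \ref{lem:model}(a) and Theorem \ref{thm:local} already prove the second
assertion of Theorem \ref{thm:main}(iii).

\bigskip

\noindent{\bf Proof of sufficiency in Theorem \ref{thm:main}(i).}
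Let $(d_I)$ be a coherent family. We construct a manifold and an element
$\delta$ to which Proposition \ref{prop:global} applies.

\medskip\noindent{\bf Step 1.} Choice of the manifold.

The number $[1]_p[k]_p$ generates $\pi_pR_p$ and is congruent to $-k\pi_p$
modulo $\pi_p^2$. So we can choose $k_p$ such that the unit
$d_p/([1]_p[k_p]_p)$ is congruent to $(qr)^{-1}$ modulo $\pi_p$. Let $\sigma$ be
the automorphism of $R_p$ induced by $\zeta_p\mapsto\zeta_p^2$. Write this unit
as $\sigma(u_p)$, and put
$$w_p^+=\sigma(u_p)/u_p,\qquad w_p^-=qr\,u_p.$$
Since $\sigma(x)\equiv x\bmod\pi_p$ and $\sigma(x)\equiv x^2\bmod 2$, we have
\begin{equation}\label{eq:w}
w_p^+w_p^-=\Theta_p^0d_p,\qquad w_p^\pm\equiv1\bmod\pi_p,\qquad
w_p^+\equiv w_p^-\bmod2.
\end{equation}
By Lemma \ref{lem:model}(b), $w_p^\pm$ generates the order ideal of
$H_1(M_0^{(p)})$ in the factor $(p,\pm)$, at every prime not dividing $2p$.

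Let $M_0$ be given by these $k_p$. By Theorem \ref{thm:local} there is a
$G$-link $L$ such that $M=(M_0)_L$ has finite first homology $H$ of order prime
to $2m$. The group $C$ acts freely on $M$, and (1) still holds.

The link $L$ descends to a $G_p$-link in $M_0^{(p)}$, on which surgery gives
$M^{(p)}$. Let $B_p$ be its linking matrix. Both $M_0^{(p)}$ and $M^{(p)}$ are
mod $2$ and mod $p$ homology spheres. By Lemma \ref{lem:order}(a),
\begin{equation}\label{eq:B}
B_p\text{ is invertible over }\Z_2[G_p]\text{ and over }\Z_p[G_p].
\end{equation}
The image $B_\emptyset$ of $B_p$ over $\Q[V]$ is the linking matrix in $M_0/C$,
so it does not depend on $p$. Let $\beta_p^\pm$ be the reduced norm of $B_p$ in
the factor $(p,\pm)$.

\begin{Claim}\label{claim:surgery}
The torsion of $M$ can be normalised so that
$\Theta_p=\beta_p^+\beta_p^-\Theta_p^0$ for $p=a,b,c$.
\end{Claim}

\demo
Let $W$ be the trace of the surgery. Take coefficients in the single ring
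$\Q(\zeta_a)\times\Q(\zeta_b)\times\Q(\zeta_c)$, so that torsions are defined up
to one sign and one element of $C$. Both $M_0$ and $M$ are acyclic. Each pair
$(W,M_0)$, $(W,M)$ has only $2$-handles, so $H_2(W)$ is free with two bases.
They are related by the intersection matrix, whose $p$-component is $B_p$ acting
in the representation induced from $\psi_p$. This representation is the sum of
the factors $(p,+)$ and $(p,-)$. The claim follows from the multiplicativity of
torsion \cite[Thm 3.2]{Mi2}. Our convention is the one in which a summand
$L(k,1)$ multiplies the torsion by $k$, and this fixes the exponent of the
determinant.
\qed

\bigskip

In particular the $\Theta_p$ are real, and Lemma \ref{lem:torsion} applies.

\medskip\noindent{\bf Step 2.} Definition of $\delta$, and condition (a).

Define the components of $\delta$ by
$$\delta_\emptyset=\Nrd B_\emptyset,\qquad \delta_p^\pm=\beta_p^\pm w_p^\pm,
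\qquad \delta_I=\Theta_Id_I\quad(|I|\ge2).$$
They are real, so $\delta^*=\delta$. Let $\ell\nmid2m$. At the levels with
$|I|\le1$, $\delta$ generates $\ord(H\otimes\Z_\ell)$ by Lemma
\ref{lem:order}(b), applied to $M_0/C$ and to $M_0^{(p)}$. At the other levels
it does so because $\Theta_I$ does and $d_I$ is a unit. This is condition (a).

Lemma \ref{lem:order}(b) also shows that $\delta_q^\pm$ is a unit at $p$. Indeed
$M$ is a mod $p$ homology sphere, so $H_1(M^{(q)};\Z_p)=C_p$, and $C_q$ acts
trivially on this group. By (\ref{eq:w}) and Claim \ref{claim:surgery},
$\delta_q^+\delta_q^-=\Theta_qd_q$. Lemma \ref{lem:torsion}(b) and the coherence
of $(d_I)$ now give the following congruences between units at $p$:
\begin{equation}\label{eq:cong}
\delta_{pq}\equiv\delta_q^+\delta_q^-,\qquad
\delta_{pqr}\equiv\delta_{qr}\qquad\bmod\pi_p.
\end{equation}
Finally, for $|I|\ge2$, $\delta_I$ is a unit at $2$, since $M$ is a mod $2$
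homology sphere.

\medskip

It remains to check condition (b). Call a central element \emph{good} if it is
the reduced norm of an invertible Hermitian matrix. Block sums show that
products of good elements are good, and that we may work separately in each
direct factor of the group ring.

We use two facts. First, the norm of an unramified Galois extension of complete
semilocal rings is onto on units. Second, let $v\in V\setminus\{1\}$ and
$y\in\Q(\zeta_I)$. Then $yv$ is Hermitian if and only if $v(\bar y)=y$. Its
reduced norm is $N_V(y)=\prod_{v'\in V}v'(y)$ if $|I|\ge2$. If $I=\{p\}$ and
$v\neq v_p$, it is $-y\bar y$ in each of the two factors.

\medskip\noindent{\bf Step 3.} Condition (b) at the prime $2$.

The ring $\Z_2[G]$ is the product of the rings
$(\Z_2\otimes\Z[\zeta_I])\rtimes V$. At level $\emptyset$, $\delta$ is good by
(\ref{eq:B}).

At level $p$, the pair $(\beta_p^+,\beta_p^-)$ is good by (\ref{eq:B}). By
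(\ref{eq:w}), the pair $(w_p^+,w_p^-)$ is a unit of the group ring
$(\Z_2\otimes R_p)[\langle v_p\rangle]$. So it equals $-y\bar y$ for a unit $y$
of $(\Z_2\otimes\Z[\zeta_p])[\langle v_p\rangle]$, and it is the reduced norm of
the Hermitian element $yv_q$.

At level $\{p,q\}$, write $\delta_{pq}=N_V(y)$ with $y$ a unit of
$\Z_2\otimes\Z[\zeta_p,\zeta_q]$, and use $yv_r$. At level $\{a,b,c\}$, the
group $V$ acts on $\Z[\eta_a,\zeta_b,\zeta_c]$ with fixed ring $R_{abc}$. Write
$\delta_{abc}=N_V(y)$ with $y$ a $2$-adic unit of this ring, and use $yv_a$.

\medskip\noindent{\bf Step 4.} Condition (b) at a prime $p\mid m$.

The ring $\Z_p[G]$ is the product, over $I\subset\{q,r\}$, of the rings
$$\Lambda_{p,I}=(\Z_p\otimes\Z[\zeta_I])[C_p]\rtimes V.$$
The factor $\Lambda_{p,I}$ involves the levels $I$ and $I\cup p$.

We first observe that a real central element $x$ is good if it equals $1$ at
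level $I$ and is congruent to $1$ modulo $\pi_p$ at level $I\cup p$. As $p$ is
odd, $x$ has a square root and a fourth root of the same kind. Each such root
has the form $1+(2-t_p-t_p^{-1})y$, where $y$ is a polynomial over $\Z_p$ in
$t_p+t_p^{-1}$, in the $\eta_s$ with $s\in I$, and also in $v_p$ when
$I=\emptyset$. So it is a central Hermitian unit of $\Lambda_{p,I}$. The reduced
norm of the square root is $x$ if $I=\emptyset$. Otherwise the reduced norm of
the fourth root is $x$.

For $I=\emptyset$, $\delta$ is $\Nrd B_p$ times such an element, by
(\ref{eq:w}). It is good by (\ref{eq:B}).

For $I=\{q\}$, choose units $y_\pm$ of $\Z_p\otimes\Z[\zeta_q]$ with
$-y_\pm\bar y_\pm=\delta_q^\pm$, and put
$$h=\Bigl(y_+\frac{1+v_q}2+y_-\frac{1-v_q}2\Bigr)v_p.$$
This is a Hermitian unit, with reduced norm $\delta_q^\pm$ in the factor
$(q,\pm)$. On $C_q\rtimes V$, the representation of level $\{p,q\}$ restricts to
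the sum of the two representations $(q,\pm)$. So $h$ has reduced norm
$\delta_q^+\delta_q^-$ at level $\{p,q\}$. By (\ref{eq:cong}) and the
observation above, $\delta/\Nrd h$ is good, and hence so is $\delta$.

For $I=\{q,r\}$, choose a unit $y$ of $\Z_p\otimes\Z[\zeta_q,\zeta_r]$ with
$N_V(y)=\delta_{qr}$. The Hermitian unit $yv_p$ has reduced norm $\delta_{qr}$
at both levels, and we conclude by (\ref{eq:cong}) in the same way.

\medskip
Proposition \ref{prop:global} now gives an action of $G$ on an integral homology
sphere.
\qed

\section{Examples}

In this section we decide the existence of coherent families for the triples in
parts (ii) and (iii) of Theorem \ref{thm:main}.

\subsection{Groups which act on an integral homology sphere}

Assume that $b\equiv1\bmod4$, and that $a$ and $c$ are congruent to $3$ modulo
$4$ and to $1$ modulo $b$. By quadratic reciprocity, after exchanging $a$ and
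$c$ if necessary, $a$ is a square modulo $c$ and $-c$ is a square modulo $a$.

Consider families $x=(x_I)$, with $x_I\in R_I$, such that $x_I$ is a unit for
$|I|\ge2$ and $x_p$ is coprime to $qr$. As $R_{I\cup p}/\pi_p=R_I/p$, such a
family has a \emph{defect}
$$\partial x=\bigl(x_{I\cup p}/x_I \bmod\pi_p\bigr)\in
\prod_{p\notin I\ne\emptyset}(R_I/p)^\times.$$
The map $\partial$ is multiplicative. Let $\mathcal O$ be the quotient of this
finite abelian group by the defects of the families consisting of units. Let
$o_p\in\mathcal O$ be the class of the family with $x_p=\pi_p$ and all other
entries $1$. A coherent family exists if and only if $o_ao_bo_c=1$.

\begin{Claim}
$(o_ao_bo_c)^2=1$.
\end{Claim}

\demo
Consider the family
$$x_p=\pi_p^2,\qquad x_{pq}=(\eta_p-\eta_q)^2,\qquad
x_{abc}=\eta_a^2+\eta_b^2+\eta_c^2-\eta_a\eta_b\eta_c-4.$$
Up to roots of unity, $\eta_p-\eta_q$ is the product of the two numbers
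$1-\zeta_p\zeta_q^{\pm1}$, and $x_{abc}$ is the product of the four numbers
$1-\zeta_a\zeta_b^{\pm1}\zeta_c^{\pm1}$. So these entries are units.
Substituting $\eta_p=2$ shows that $\partial x=1$.
\qed

\begin{Claim}
Each of $o_a,o_b,o_c$ has odd order.
\end{Claim}

\demo
The rings $R_b/a$ and $R_b/c$ are products of copies of $\F_a$ and $\F_c$, and
these fields contain the $b$-th roots of unity. Non-zero squares in $\F_a$ and
$\F_c$ have odd order. Hence $-\pi_b=[1]_b^2$ has odd order modulo $a$ and
modulo $c$. So $o_b$ has odd order.

The exponent $(a-1)/2$ is odd, and $\pi_a^{(a-1)/2}$ is $a$ times a unit. So an
odd power of $o_a$ is represented by the family with $x_a=a$ and all other
entries $1$. Since $a$ is $1$ modulo $b$ and a square modulo $c$, its defect has
odd order.

Choose $k$ with $k^2\equiv-1\bmod b$. The unit $e=[k]_b/[1]_b$ of $R_b$ is
congruent to $k$ modulo $\pi_b$. As above, an odd power of $o_c$ is represented
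by the family with $x_c=-c$, $x_{bc}=e^2$ and all other entries $1$. Four
components of its defect may be non-trivial. Up to inversion they are
$$-c\bmod a,\qquad e^2/(-c)\bmod\pi_b,\qquad e^2\bmod c,\qquad e^2\bmod a.$$
The second is $1$. The others are squares in $\F_a$, in $R_b/c$ and in $R_b/a$,
so they have odd order.
\qed

\bigskip

The two claims give $o_ao_bo_c=1$. This proves Theorem \ref{thm:main}(ii).

\bigskip

\noindent{\bf Proof of Corollary \ref{cor:exotic}.}
Take $b=5$ and any two primes $a,c\equiv11\bmod20$, for instance $11$ and $31$.
The group $G(a,5,c)$ acts on an integral homology sphere. It is not a subgroup
of $SO(4)$, so it does not act on $\S^3$ \cite{DL}. By Smith theory, a
four-group cannot act freely on a mod $2$ homology sphere.
\qed

\subsection{Groups which act only on mod $k$ homology spheres}

Assume that $a\equiv b\equiv c\equiv3\bmod4$ and that $(d_I)$ is coherent. The
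norm of $d_p$ to $\Q$ is $s_pp$, with $s_p=\pm1$. All the conjugates of $d_{pq}$
over $K_p$ are congruent to $d_p$ modulo $\pi_q$. So the norm $\nu=\pm1$ of
$d_{pq}$ to $\Q$ satisfies $\nu\equiv(s_pp)^{(q-1)/2}\bmod q$. Exchanging $p$
and $q$, we get
$$s_p\left(\frac pq\right)=\nu=s_q\left(\frac qp\right).$$
Quadratic reciprocity gives $s_p=-s_q$. This cannot hold for all three pairs,
which completes the proof of Theorem \ref{thm:main}(iii). For example,
$G(3,7,11)$ acts on a mod $k$ homology sphere for every $k$, but on no integral
homology sphere.

\section{Simple groups and cyclic branched covers}

\noindent{\bf Proof of Theorem \ref{thm:simple}.}
Necessity is the theorem of \cite{MZ} quoted in the introduction. Let
$G=PSL(2,q)$ with $q\ge5$ odd. We use the following classical facts
\cite[Chap.~3, \S6]{Su}. All involutions of $G$ are conjugate. The centraliser
$Z$ of an involution $\tau$ is dihedral of order $4r$, possibly with $r=1$, and
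contains a Sylow $2$-subgroup $P$. Every four-group lies in a subgroup
isomorphic to $A_4$. We also use that $H_2(G;\Z)$ is $\Z/2$ for $q\neq9$ and
$\Z/6$ for $q=9$, its $2$-part being detected by the extension $SL(2,q)$.

A semisimple element of $G$ lies in a dihedral subgroup, in which it is
inverted. An upper triangular unipotent element is conjugate to its inverse only
if $-1=s^2$ in $\F_q$, and then the involution $\operatorname{diag}(s,s^{-1})$
inverts it. So hypothesis (3) holds for $\Pi=\{2\}$. It remains to construct a
$G$-manifold satisfying (1) and (2).

\medskip\noindent{\bf Step 1.} A neighbourhood of the singular set.

Let $A_4$ act by rotations on a ball. Attach four $1$-handles equivariantly,
each joining the two ends of an axis of order $3$, and call the result $U$. The
quotient $U/A_4$ is a solid torus, and its boundary has one cone point, of order
$2$. Fix an involution $t\in A_4$ and a point $x\in\partial U$ fixed by $t$.

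Write $Z=\langle\rho,s\rangle$, where $\rho$ has order $2r$, $\rho^r=\tau$, and
$s$ is a reflection. The four-groups $V_1=\langle\tau,s\rangle$ and
$V_2=\langle\tau,s\rho\rangle$ generate $Z$. Choose embeddings
$\iota_j:A_4\to G$ whose images contain $V_j$, with $\iota_j(t)=\tau$. Let $\NN$
be obtained from the disjoint union of $G\times_{\iota_1}U$ and
$G\times_{\iota_2}U$ by attaching $G\times_{\langle\tau\rangle}(D^2\times[0,1])$.
The basic handle joins the two copies of $[1,x]$, and $\tau$ acts on it by a
half-turn.

The group $G$ acts freely on $\partial\NN$. The fixed-point set of $\tau$ in
$\NN$ is the coset graph with edges $Z/\langle\tau\rangle$ and vertices
$Z/V_1\sqcup Z/V_2$. This is a single circle, on which $Z/\langle\tau\rangle$
acts as a dihedral group in the standard way.

\medskip\noindent{\bf Step 2.} Closing up.

The surface $\partial\NN/G$ is the union of two one-holed tori. Its monodromy
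defines a class in the bordism group $\Omega_2(BG)=H_2(G;\Z)$. The $2$-part of
this class is $c_1c_2=\pm1$, where $c_j\in SL(2,q)$ is the commutator of lifts
of the two generators of the $j$-th torus. Each $c_j$ is a lift of $\tau$.

Conjugate $\iota_2$ by an element of $V_2\setminus\langle\tau\rangle$. This
changes neither its image nor its value on $t$. It replaces $c_2$ by $-c_2$,
because $V_2$ lifts to a quaternion group. So we may assume that the $2$-part
vanishes.

If $q=9$, the $3$-part is generated by the torus with monodromy a Sylow
$3$-subgroup $T\cong(\Z/3)^2$. We cancel it by adding to $\NN$ copies of
$G\times_T(\S^1\times D^2)$, with $T$ rotating the two factors.

Now $\partial\NN$ bounds a free $G$-manifold. Glue it to $\NN$, and make the
result connected by equivariant connected sums at free points. We obtain a
closed $G$-manifold $M$ which satisfies (1), and in which every involution fixes
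exactly one circle.

\medskip\noindent{\bf Step 3.} The singular set of $P$.

Let $Z$ act on $\S^3\subset\mathbb C^2$ by
$\rho(z,w)=(e^{2\pi i/r}z,e^{\pi i/r}w)$, with $s$ acting as complex
conjugation. In both $M$ and $\S^3$, only the involutions of $P\setminus\{1\}$
have fixed points, and each fixes one circle. The circles fixed by $\tau$ in the
two manifolds are $Z$-homeomorphic.

Let $s'\neq\tau$ be an involution of $P$. It has two fixed points on the circle
of $\tau$. They divide the circle of $s'$ into two arcs, which $\tau$ exchanges.
Interior points of these arcs have stabiliser $\langle s'\rangle$ in $P$, since
every four-group in $P$ contains $\tau$. This description determines the
singular set of $P$ as a $P$-space, and it is the same in $M$ and in $\S^3$.
Lemma \ref{lem:degree} gives (2), and Theorem \ref{thm:local} concludes the
proof.
\qed

\bigskip

\noindent{\bf Proof of Corollary \ref{cor:knots}.}
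Let $M$ be one of the homology spheres constructed above, and let $\tau$ be an
involution of the group acting on it. Its fixed-point set is non-empty, hence a
circle by Smith theory. So $M\to M/\tau$ is a $2$-fold cover branched along a
knot. Since $\tau$ has a fixed point, $H_1(M)\to H_1(M/\tau)$ is onto. Therefore
$M/\tau$ is a mod $2$, respectively integral, homology sphere.
\qed

\end{document}
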